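\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\id}{{\rm id}}
\newcommand{\one}{{\bf 1}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
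\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[The monodromy group of Hitchin's connection]
{The Monodromy Group of Hitchin's connection in Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The spaces of generalized theta functions of level $k$ form a vector
bundle on the moduli of curves, and N. Hitchin \cite{H} endowed it
with a flat projective connection. X. Sun and I-H. Tsai \cite{ST}
constructed the connection algebraically and extended it, with
logarithmic poles, to some nodal curves. Its monodromy is much less
understood. For $\SL_2$ it is infinite at all but a few levels
(\cite{Fu}, \cite{M}, see also \cite{LPS}). When $k+2$ is prime,
J. Roberts \cite{R} proved that it is irreducible, and M. Larsen and
Z. Wang \cite{LW} determined its closure. Their theorem was extended
to pointed curves in \cite{DGS}. For some other levels see \cite{Ko},
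and for $\SL_r$ in genus zero see \cite{FLW}. In this paper, we
determine {\it the connected algebraic monodromy group of Hitchin's
connection for every simple group and every sufficiently large level,
once the genus exceeds an explicit bound}. No arithmetic condition is
imposed on the level.

Let $G$ be a simple and simply connected complex group, with centre
$Z_G$ and group of diagram automorphisms $\Out$. Let $V$ be the space
of generalized theta functions of level $k$ on a curve $C$ of genus
$g$, with one marked point carrying an arbitrary weight $\lambda$ of
level $k$. The choice $\lambda=0$ gives the moduli space of
$G$-bundles. For $G=\SL_r$, the choice $\lambda=k\varpi_d$ gives the
moduli space of bundles of rank $r$ with a fixed determinant of degree
$d$. There is an evident constraint on the monodromy. The group
$H^1(C,Z_G)$ and the stabilizer of $\lambda$ in $\Out$ act
projectively on $V$, and the group $F$ which they generate is
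normalized by the monodromy up to scalars (cf. Definition
\ref{defF}). Write
$$V=\bigoplus_{\xi}N_{\xi}\otimes M_{\xi},$$
where the $N_\xi$ are the distinct irreducible $F$-modules occurring
in $V$. Our main result (cf. Theorem \ref{main}) says that there is no
other constraint. Let $D=O(k^{\dim G})$ be the sum of the squares of
the quantum dimensions at level $k$. {\it If $k\ge k_0(G)$ and
$g\ge 3D^4$, then the identity component of the Zariski closure of
the monodromy group in $\PGL(V)$ is the image of}
$$\prod_{\xi}\SL(M_{\xi}).$$
In particular, for $G=G_2,F_4,E_8$ the monodromy is dense in the
projective unitary group of $V$.

We work on the topological side. Hitchin's connection is the
connection on conformal blocks (\cite{L}, \cite{BMW}), whose monodromy
is the Reshetikhin--Turaev representation of the mapping class group
attached to the quantum group of $G$ (see \cite{AU} for $\SL_r$, and
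\cite{BK}, \cite{DW} together with \cite{Fi} in general). All our
statements are proved for this representation.

The method of \cite{R}, on which \cite{LW} depends, needs the
eigenvalues of a Dehn twist to separate the weights of level $k$. They
fail to do so at many composite levels, and in higher rank there are
far more weights than eigenvalues. They do, however, distinguish the
zero weight from all the other {\it small} weights, and we arrange to
need nothing more. We prove that an operator on $V\otimes V$ commuting
with the monodromy extends to all higher genera, so that we may add as
many auxiliary handles as we like. A new handle carries the zero
weight. Galois symmetry replaces this by a nonzero weight of size
$O(\log k)$, and from there we pass to a fixed representation $U$ of
$G$. Moving the feet of such handles over the surface, we draw
arbitrary links coloured by $U$. Finally, these links span the
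centralizer of $F$.

Some levels have to be excluded, since exceptional modular invariants
give additional flat subbundles (cf. \cite{AF}). We do not compute
$k_0(G)$. We expect that the bound on $g$ can be made independent of
$k$, but our method does not give this, and it says nothing about
$k\to\infty$ in a fixed genus.

In Section 2 we deduce the main theorem from Theorem \ref{stab} and
Theorem \ref{links}. The first of these, which holds for any unitary
modular category, is proved in Section 3. The second is proved in
Section 4. These two sections are independent of each other.

Several ideas come from elsewhere. The passage from $V\otimes V$ to
the monodromy group is that of Larsen's alternative \cite{Ka}. Galois
symmetry is due to Coste and Gannon \cite{CG}, and the small Galois
conjugates of the zero weight are used in \cite{Ga} to study
extensions of affine vertex algebras. Point pushing is used to prove
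irreducibility in \cite{KS}. Section 3 is a quantum version of the
pigeonhole argument of \cite{DT}, organized in the spirit of the ring
of components of \cite{EVW}. The induction in Lemma \ref{gen} is
modelled on the light ladders of \cite{E}.

\section{Auxiliary handles and the monodromy group}

\begin{notation}
Let $\fg$ be the Lie algebra of $G$, $\Lambda$ the root lattice,
$\rho$ the half sum of the positive roots, and $\kappa=k+h^{\vee}$.
Long roots have square length $2$, and $c(\mu)=(\mu,\mu+2\rho)$. Let
$\sC$ be the unitary modular category of $\fg$ at level $k$, that is,
the quotient of the category of tilting modules of the quantum group
by the negligible morphisms (\cite{BK}, \cite{W}). Its simple objects
$L_\mu$ are indexed by the set $\Pi_k$ of dominant weights of level
$\le k$. They have dimensions $d_\mu>0$ and twists
$$\theta_\mu=\exp(\pi\sqrt{-1}\,c(\mu)/\kappa).$$
We put $D=\sum d_\mu^2$. Let $U$ be the self-dual simple object whose
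highest weight is the highest short root. This weight is the unique
minimum of $c$ on the nonzero dominant weights in $\Lambda$.
\end{notation}

{\it The phrase ``$k$ is large'' always means that $k$ exceeds a
constant depending only on $G$.}

Let $\Sigma_g$ be the boundary connected sum of $g$ one-holed tori,
which we call {\it handles}. Let $\alpha_i$, $\beta_i$ be the meridian
and the longitude of the $i$-th handle. Cutting along $\alpha_i$
produces two holes, the {\it feet} of the handle. We recall what we
need from the topological field theory of a unitary modular category
(\cite{T}, \cite{BK}). Put $\HH=\bigoplus X\otimes X^*$, the sum being
over the simple objects. The Hilbert space of $\Sigma_g$ with boundary
colour $B$ is
$$V_g(B)=\Hom(B,\HH^{\otimes g}).$$

i) A system of disjoint simple closed curves gives an orthogonal
decomposition of $V_g(B)$, indexed by the {\it colours} (simple
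objects) of the curves. Each summand is the space of the cut surface.
The Dehn twist $T_\gamma$ acts by $\theta_X$ where $\gamma$ has colour
$X$. These operators generate a projective unitary representation of
the mapping class group.

ii) A coloured ribbon graph $\ell\subset\Sigma_g\times[0,1]$ defines
an operator $W(\ell)$, compatibly with stacking and with the action of
mapping classes. A simple closed curve $\gamma$ coloured by $Y$ gives
an operator $W_Y(\gamma)$, which acts by $S_{YX}/S_{\one X}$ where
$\gamma$ has colour $X$.

iii) Operators supported on some consecutive handles act by
endomorphisms of the corresponding factors $\HH$. The interchange of
two adjacent handles acts, up to a scalar, by the braiding.

iv) Let $\iota_X:\one\to X\otimes X^*\subset\HH$ be the normalized
coevaluation. We also write $\iota_X$ for the isometry
$V_g(B)\to V_{g+1}(B)$ which it induces, and $\alpha$, $\beta$ for the
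curves of the new handle. The $\iota_X$ are the standard basis of the
projective representation of $\SL_2(\Z)$ generated by $T_\alpha$ and
$T_\beta$, and
$$T_\alpha\iota_X=\theta_X\iota_X,\qquad
W_Y(\beta)\iota_X=\sum_Z[Y\otimes X:Z]\,\iota_Z.$$

Now fix $\lambda\in\Pi_k$ and write $V_g=V_g(L_\lambda)$ for the space
attached to $\sC$. Let $\Gamma_g\subset\GL(V_g)$ be generated by the
$T_\gamma$ and the scalars of modulus one. For $z\in Z_G$, let $J_z$
be the corresponding invertible object of $\sC$ (the simple current).
Its double braiding with $L_\mu$ is the scalar $\mu(z)$.

\begin{defn}\label{defF}
i) Let $F\subset\GL(V_g)$ be generated by the $W_{J_z}(\gamma)$, for
$z\in Z_G$ and $\gamma$ nonseparating, and by the stabilizer
$\Out_\lambda$ of $\lambda$. Here $\Out$ acts on the quantum group,
preserving its ribbon structure, hence on $\sC$ and on
$\bigoplus_\mu V_g(L_\mu)$, where it commutes with the $T_\gamma$.

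ii) Let $\sW\subset\End(V_g)$ be the algebra spanned by the $W(\ell)$,
where $\ell$ runs over the framed links coloured by $U$.
\end{defn}

Up to a scalar, a product of operators $W_{J_z}(\gamma)$ depends only
on its class in $H_1(\Sigma_g,Z_G)$ (for $\SL_2$ this is the Heisenberg
action of \cite{BHMV}). Thus $F$ is finite modulo scalars, and
$\Gamma_g$ normalizes $\C^*F$. We write
$V_g=\bigoplus N_\xi\otimes M_\xi$ as in the Introduction, so that
$\End_F(V_g)=\bigoplus\End(M_\xi)$.

The space $V_g\otimes V_g$ is the one attached to $\sC\boxtimes\sC$.
Let $\sK_g\subset\End(V_g\otimes V_g)$ be the commutant of its Dehn
twists, that is, of the diagonal action of $\Gamma_g$. For
$P\in\sK_{g+1}$ and simple objects $X$, $Y$ of $\sC\boxtimes\sC$, put
$$P_{Y,X}=\iota_Y^*P\iota_X\in\sK_g.$$

\begin{thm}\label{stab}
i) If $g+1>D$, the $\Gamma_g$-translates of $\iota_{\one}V_{g-1}$ span
$V_g$.

ii) If $g\ge 3D^4$, the map $\sK_{g+1}\to\sK_g$,
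$P\mapsto P_{\one,\one}$, is bijective.
\end{thm}

\begin{proof} See Lemma \ref{pigeon} and Theorem \ref{cap}.\end{proof}

\begin{thm}\label{links}
If $k$ is large, then $\sW=\End_F(V_g)$ for all $g\ge1$ and all
$\lambda$.
\end{thm}

\begin{proof} See Section 4.\end{proof}

{\it In the rest of this section, $k$ is large and $g\ge 3D^4$.} We
put
$$U_1=U\boxtimes\one,\qquad U_2=\one\boxtimes U,\qquad
x^{(1)}=x\otimes 1,\qquad x^{(2)}=1\otimes x$$
for $x\in\End(V_g)$. The following remark will be used twice. Let
$\iota,\iota':V_g^{\otimes2}\to V_h^{\otimes 2}$ be linear maps, let
$P\in\sK_h$, and let $t$ belong to the algebra generated by the Dehn
twists on $V_h^{\otimes2}$. Since $Pt=tP$,
\begin{gather}\label{inter}
t\iota=\iota x,\quad {\iota'}^*t=y\,{\iota'}^*
\quad\Longrightarrow\quad
({\iota'}^*P\iota)\,x=y\,({\iota'}^*P\iota).
\end{gather}

\begin{prop}\label{galois}
For $P\in\sK_{g+1}$ and $i=1,2$, one has
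$$P_{\one,\one}=P_{U_i,U_1}+P_{U_i,U_2}.$$
\end{prop}

\begin{proof}
There is an integer $m$, depending only on $G$, such that the twists
and the ratios $S_{\mu\nu}/S_{0\nu}$ are respectively $m\kappa$-th
roots of unity and sums of such. Let $a$ be the least prime not
dividing $12m\kappa$. Then $a=O(\log\kappa)$ by Chebyshev's estimate,
so that $\omega=(a-1)\rho$ lies in $\Pi_k$. Put
$A=L_\omega\boxtimes L_\omega$, a self-dual object.

If $L_\mu\boxtimes L_\nu$ is a summand of a product of at most three
of the objects $A$, $U_1$, $U_2$, we call it {\it small}. Then
$c(\mu)+c(\nu)=O(\log^2\kappa)$, which is less than $2\kappa$. Hence
\begin{gather}\label{small}
\text{the twist of a small object $L_\mu\boxtimes L_\nu$ determines
$c(\mu)+c(\nu)$.}
\end{gather}
In particular $\one$ is the only small object of twist $1$.

By \cite{DLN}, Theorem II, the signed permutation matrix which
describes the action of the Galois automorphism $\zeta\mapsto\zeta^a$
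on the $S$-matrix belongs to the image of $\SL_2(\Z)$. The ratio
$S_{\mu\nu}/S_{0\nu}$ is the value of the character of highest weight
$\mu$ at $\exp(-2\pi\sqrt{-1}(\nu+\rho)/\kappa)$. So this permutation
sends $0$ to $\omega$. Thus a product of Dehn twists on the last
handle carries $\iota_\one$ to $\iota_A$, up to a scalar of modulus
one. By Theorem \ref{stab} ii), there is $P'\in\sK_{g+2}$ with
$$P=P'_{\one,\one}=P'_{A,A}.$$

We claim that $P$ commutes with $W_A(\gamma)$ for any nonseparating
curve $\gamma\subset\Sigma_{g+1}$. Let $\gamma'$ be a band sum of
$\gamma$ and $\alpha_{g+2}$, and put
$\varphi=T_{\gamma'}T_\gamma^{-1}T_{\alpha_{g+2}}^{-1}$. This mapping
class pushes one foot of the last handle along $\gamma$. It preserves
the colour of $\alpha_{g+2}$, and acts as the double braiding of this
colour with the colour of $\gamma$. Closing up the strand gives
$$\iota_A^*\varphi\,\iota_A=d_A^{-1}W_A(\gamma).$$
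Let $e$ be the projector onto the fixed space of the Dehn twist about
the boundary of the last handle. Where $\alpha_{g+2}$ has colour $A$,
the colours of this boundary are summands of $A\otimes A$. So there
$e=\iota_A\iota_A^*$, by (\ref{small}). Now (\ref{inter}), with
$t=e\varphi e$ and $\iota=\iota'=\iota_A$, proves the claim.

Take $\gamma=\beta_{g+1}$. The equality
$\iota_{U_i}^*W_A(\gamma)^2P\iota_\one
=\iota_{U_i}^*PW_A(\gamma)^2\iota_\one$ reads
$$\sum_Z[A\otimes A\otimes Z:U_i]\,P_{Z,\one}
=\sum_Z[A\otimes A:Z]\,P_{U_i,Z}.$$
Since $P$ commutes with $T_{\alpha_{g+1}}$, we have $P_{Y,X}=0$ unless
$\theta_X=\theta_Y$. By (\ref{small}), only $Z=\one$ contributes on
the left. On the right the weights of $Z$ lie in $\Lambda$, so by the
minimality of $U$ only $Z=U_1,U_2$ contribute. All three coefficients
are equal to $[L_\omega\otimes L_\omega:U]$. As $2\omega\in\Pi_k$,
this is the classical multiplicity. As $\omega$ is regular, it is the
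dimension of the zero weight space of $U$ (by the formula of
\cite{PRV} recalled in the proof of Lemma \ref{gen}), which is not
zero.
\end{proof}

\begin{prop}\label{draw}
Let $\ell\subset\Sigma_g\times[0,1]$ be a framed link coloured by $U$.
For all sufficiently large $N$, all $P\in\sK_{g+N}$ and all
$i,j\in\{1,2\}$, the operator
$Q=(\iota_{U_i}^*)^NP(\iota_{U_j})^N$ satisfies
$$W(\ell)^{(i)}Q=Q\,W(\ell)^{(j)}.$$
\end{prop}

\begin{proof}
Let $H_j\subset V_{g+N}^{\otimes2}$ be the summand where the $N$ new
meridians have colour $U_j$. Its $j$-th tensor factor is the space of
$\Sigma_g$ with $2N$ points coloured by $U$ (the feet), and its other
factor is $V_g$. Consider tangles $\tau\subset\Sigma_g\times[0,1]$
from the feet to the feet. Say that $\tau$ is {\it realized} if some
element of the algebra generated by the Dehn twists preserves the
colours of the new meridians and acts on $H_j$ as $W(\tau)^{(j)}$, for
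both $j=1$ and $j=2$. This does not depend on the framing of $\tau$,
and a composite of realized tangles is realized.

Pure braids are realized. Indeed, they are generated by the pushes of
a foot along simple loops. These are given by products of three twists
like $\varphi$ above, which act trivially on the factor where the foot
has colour $\one$.

For an embedded arc joining two feet $p$, $q$, the tangle $e_{pq}$
formed by a cap and a cup along this arc is realized. Indeed, by
(\ref{small}) it acts as $d_U$ times the projector onto the fixed
space of the Dehn twist about the curve which surrounds the arc.

Let $x$, $y$ be the feet of the last handle, joined by the standard
arc. Let $\sigma$ be the half twist along an arc joining two other
feet $p$, $q$. Drag the middle of this arc to $x$, so as to get a
tripod with centre $x$ and ends $p$, $q$, $y$. In the composite
$$e_{xy}\,e_{xq}\,e_{xp}\,e_{xy}$$
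taken along the legs of the tripod, the strand at $p$ first moves to
$y$, then the strand at $q$ moves to $p$, and then the strand at $y$
moves to $q$. So this composite is $\sigma^{\pm1}$ on the first $2N-2$
feet together with $e_{xy}$. Since $\sigma^2$ is pure, every braid on
the first $2N-2$ feet, together with $e_{xy}$, is realized.

For $N$ large, $\ell$ can be put in bridge position: it consists of
$N-1$ standard cups, a braid $b$, and $N-1$ standard caps. Compose $b$
on both sides with the caps and cups along all $N$ standard arcs. The
result is realized, and it acts on $H_j$ as
$(\iota_{U_j})^NW(\ell)^{(j)}(\iota_{U_j}^*)^N$ times a nonzero scalar
independent of $j$. We conclude by (\ref{inter}).
\end{proof}

Let $\fh\subset\End(V_g)$ be the Lie algebra of the Zariski closure of
$\Gamma_g$. We first bound it from above.

\begin{lem}\label{upper}
One has $\fh\subset\C\cdot\id+\bigoplus_\xi\mathfrak{sl}(M_\xi)$.
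\end{lem}

\begin{proof}
The automorphisms of $\C^*F$ which fix $\C^*$ form a finite group. So
the mapping classes commuting with $F$ form a subgroup $\Gamma'$ of
finite index, which acts projectively through $\prod\GL(M_\xi)$.

Let $\gamma$, $\gamma'$ be a bounding pair, oriented so as to be
homologous. Their colours are congruent modulo $\Lambda$. If a curve
$\delta$ has intersection number $n$ with them, then, with suitable
orientations, $W_{J_z}(\delta)$ tensors both colours by $J_{z^n}$.
This multiplies the twist of $L_\mu$ by $\theta_{J_{z^n}}\mu(z)^n$,
which depends only on $\mu$ modulo $\Lambda$. Hence
$T_\gamma T_{\gamma'}^{-1}\in\Gamma'$. By \cite{J}, $\Gamma'$ contains
the Torelli group, and so by \cite{Ha} its abelianization is finite.
Therefore the characters
$$(\det\nolimits_{M_\xi})^{\dim M_{\xi'}}
(\det\nolimits_{M_{\xi'}})^{-\dim M_\xi}$$
of $\Gamma'$, which are insensitive to scalars, have finite order. The
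lemma follows.
\end{proof}

\begin{lem}\label{nonscalar}
On no $M_\xi$ does $\fh$ act by scalars. In particular
$\dim M_\xi\ge2$.
\end{lem}

\begin{proof}
Let $V'$ be the sum of those $N_\xi\otimes M_\xi$ on which $\fh$ acts
by scalars. It is stable under $\Gamma_g$ and $\sW$, and the image of
$\Gamma_g$ in $\GL(V')$ is virtually abelian. Suppose $V'\ne0$. Then
$\iota_\one^*V'\ne0$ by Theorem \ref{stab} i).

Where $\alpha_g$ has colour $L_\mu$, the operator $W_U(\alpha_g)$ acts
by the scalar
$$s(\mu)=\sum_\delta\cos\frac{2\pi(\delta,\mu+\rho)}{\kappa}
=C_1-C_2\frac{|\mu+\rho|^2}{\kappa^2}+O(\kappa^{-4}).$$
Here $\delta$ runs over the weights of $U$, the constant $C_2$ is
positive, and $\mu$ is bounded. So there is a polynomial $f$ with
$f(s(0))=1$ and $f(s(\mu))=0$ for the other summands $L_\mu$ of
$U\otimes U$. Then
$$\iota_U^*\,W_U(\beta_g)\,f(W_U(\alpha_g))=\iota_\one^*,$$
whence $\iota_U^*V'\ne0$. This subspace of $V_{g-1}$ is again stable
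under Dehn twists and links. Repeating the argument, we get
$(\iota_U^*)^2V'\ne0$.

Project $V'$ to the summand $V_{g-2}\otimes\Hom(\one,U^{\otimes4})$ of
$V_g$, where the last two meridians have colour $U$ and the curve
enclosing the last two handles has colour $\one$. Let
$K\subset\Hom(\one,U^{\otimes4})$ be the smallest subspace such that
$V_{g-2}\otimes K$ contains the image. Let $T$, $T'$ be the twists
about the curves surrounding the feet $1,2$ and the feet $2,3$. They
commute with the projection, so they generate a virtually abelian
group of unitary operators on $K$.

The closure of this group is a finite extension of a torus, hence the
closure of an increasing union of finite subgroups. As $\dim K$ is
bounded, Jordan's theorem gives an integer $n>0$, depending only on
$G$, such that $T^n$ and ${T'}^n$ commute on $K$. For $k$ large the
projectors $e$, $e'$ onto their fixed spaces are $d_U^{-1}e_{12}$ and
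$d_U^{-1}e_{23}$. These projectors commute on $K$, while
$ee'e=d_U^{-2}e$ and $d_U>1$. So $e=0$ on $K$. But $K$ is not
orthogonal to $\iota_U\otimes\iota_U$, which is fixed by $e$. This is
a contradiction.
\end{proof}

\begin{prop}\label{comm}
Every $P\in\sK_g$ commutes with $x^{(1)}+x^{(2)}$ for all $x\in\sW$.
\end{prop}

\begin{proof}
Choose finitely many links spanning $\sW$, and an integer $N$ for
which Proposition \ref{draw} applies to all of them. By Theorem
\ref{stab} ii),
$$P=(\iota_\one^*)^{4N}\widetilde P\,(\iota_\one)^{4N},\qquad
\widetilde P\in\sK_{g+4N}.$$
Apply Proposition \ref{galois} to the new handles one after another,
with $i=1$ for $2N$ of them and with $i=2$ for the others. We find
that $P$ is a sum of operators $Q$, each obtained from $\widetilde P$
by putting on every new handle some $\iota^*_{U_i}$ on the left and
some $\iota_{U_j}$ on the right.

Fix such a $Q$. For each $i$ there is an index $j(i)$ such that the
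pair $(i,j(i))$ occurs on at least $N$ handles. The order of the
handles does not matter, since $\widetilde P$ commutes with their
interchanges. Contracting the other new handles first, we get from
Proposition \ref{draw}
\begin{gather}\label{match}
x^{(i)}Q=Q\,x^{(j(i))}\qquad(x\in\sW,\ i=1,2).
\end{gather}
If $j(1)\ne j(2)$, then $Q$ commutes with $x^{(1)}+x^{(2)}$. Suppose
that $j(1)=j(2)=j$. Then
$$Q(xy)^{(j)}=x^{(1)}y^{(2)}Q=y^{(2)}x^{(1)}Q=Q(yx)^{(j)}.$$
By (\ref{match}) again, $Qw^{(j)}=0$ for all $w$ in the two-sided
ideal of $\sW$ generated by the commutators. This ideal contains $1$
by Theorem \ref{links} and Lemma \ref{nonscalar}. So $Q=0$.
\end{proof}

\begin{thm}\label{main}
There is a constant $k_0(G)$ such that, for all $k\ge k_0(G)$, all
$\lambda\in\Pi_k$ and all $g\ge3D^4$, the identity component of the
Zariski closure of the image of the mapping class group in
$\PGL(V_g)$ is the image of $\prod_\xi\SL(M_\xi)$.
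\end{thm}

\begin{proof}
The orthogonal projector of $\End(V_g)$ onto $\fh$ is a
$\Gamma_g$-invariant element of $\End(\End(V_g))$. As a
$\GL(V_g)$-module this space is isomorphic to $\End(V_g\otimes V_g)$.
By Proposition \ref{comm} the projector is annihilated by the Lie
algebra $\sW$, so $[\sW,\fh]\subset\fh$. By Theorem \ref{links} and
Lemma \ref{upper}, $\fh$ is thus an ideal of
$\bigoplus\mathfrak{gl}(M_\xi)$. By Lemma \ref{nonscalar} it contains
every $\mathfrak{sl}(M_\xi)$. So the inclusion of Lemma \ref{upper} is
an equality.
\end{proof}

\begin{cor}
Let $k$ and $g$ be as in Theorem \ref{main}.

i) An endomorphism of $V_g$ commutes with a subgroup of finite index
of the mapping class group if and only if it is in the linear span of
$F$.

ii) If $G$ is $G_2$, $F_4$ or $E_8$, the monodromy is dense in the
projective unitary group of $V_g$.

iii) Let $G=\SL_r$, $\lambda=0$ and $\gcd(r,k)=1$. Then
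$V_g=N\otimes M$ with $\dim N=r^g$. The connected monodromy group is
the image of $\SL(M)$ if $r=2$, and of $\SL(M^+)\times\SL(M^-)$ if
$r\ge3$, where $M^{\pm}$ are the eigenspaces of the involution of $M$
induced by the diagram automorphism.
\end{cor}

\begin{proof}
i) As $\dim M_\xi\ge2$, the commutant of $\prod\SL(M_\xi)$ is
$\bigoplus\End(N_\xi)$, which is the span of $F$. ii) Here $F$ is
trivial, and a Zariski dense compact subgroup of $\PGL(V_g)$ is a
maximal compact subgroup. iii) The double braiding of $L_{k\varpi_1}$
with itself is a primitive $r$-th root of unity. So the
$W_{J_z}(\gamma)$ generate a matrix algebra $\End(N)$ of size $r^g$.
The diagram automorphism normalizes it, and is therefore a tensor
product of involutions of $N$ and of $M$.
\end{proof}

\section{Stabilization of the Commutant}

In this section the unitary modular categories are arbitrary. The
dimension of such a category is the sum of the squares of the
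dimensions of its simple objects.

A sufficiently long sequence in a finite group has a consecutive
subsequence with trivial product, since two partial products must
agree. The next lemma is the quantum form of this remark.

\begin{lem}\label{pigeon}
Let $\sD$ have dimension $\Delta$, and let $g+1>\Delta$. For any
boundary colour $B$, the translates of $\iota_\one V_{g-1}(B)$ under
the mapping class group span $V_g(B)$.
\end{lem}

\begin{proof}
The image of $\iota_\one$ is the summand where $\alpha_g$ has colour
$\one$, and the mapping class group is transitive on nonseparating
curves. So we must show that a nonzero vector has a nonzero component
of colour $\one$ on some nonseparating curve.

Cut along all the meridians, and choose a disc containing exactly one
foot of each handle, these feet being placed in a row. For
$0\le i<j\le g$ let $\gamma_{ij}$ surround the feet $i+1,\dots,j$. It
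is nonseparating, as its homology class is not zero. The summand where
the meridians have given colours is of the form $\Hom(Z,X)$, where
$X=X_1\otimes\cdots\otimes X_g$ is the product of the colours of the
feet in the disc. The projector onto the colour $\one$ of
$\gamma_{ij}$ acts on it through the projector $p_{ij}\in\End(X)$ onto
the invariants of $X_{i+1}\otimes\cdots\otimes X_j$. It suffices to
prove that $\sum p_{ij}$ is positive definite.

For a simple object $Y$, let $b_i^Y:X\otimes Y\to Y\otimes X$ be the
unitary braid in which $Y$ passes over $X_1,\dots,X_i$ and under the
other strands. Let ${\rm tr}_Y$ denote the partial trace over $Y$. For
$i<j$, both ${\rm tr}_Y((b_i^Y)^*b_j^Y)$ and its adjoint are given by
a loop coloured by $Y$ around the strands $i+1,\dots,j$. By
modularity, the sum of these loops with weights $d_Y$ is
$\Delta p_{ij}$. Thus, with $b^Y=\sum_{i=0}^gb_i^Y$,
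$$\sum_Yd_Y\,{\rm tr}_Y\big((b^Y)^*b^Y\big)
=\Delta\Big(g+1+2\sum_{i<j}p_{ij}\Big).$$
Every term on the left is positive semidefinite, and the term $Y=\one$
is $(g+1)^2$. Hence $2\sum p_{ij}\ge(g+1)^2/\Delta-(g+1)>0$.
\end{proof}

\begin{thm}\label{cap}
Let $\sE$ have dimension $\Delta>1$, let $B$ be a simple object, and
let $\sK_g\subset\End(V_g(B))$ be the commutant of the Dehn twists.
Then $P\mapsto\iota_\one^*P\iota_\one$ is a bijection
$\sK_{g+1}\to\sK_g$ for $g\ge3\Delta^2$.
\end{thm}

Theorem \ref{stab} ii) is the case $\sE=\sC\boxtimes\sC$,
$\Delta=D^2$.

\begin{proof}
We work in $\sD=\sE\boxtimes\overline{\sE}$, where $\overline{\sE}$ is
the complex conjugate category. It has dimension $\Delta^2$. Its space
with boundary colour $B\boxtimes\overline B$ is $\End(V_g(B))$, on
which the Dehn twists act by conjugation. The projective factors of
$\sE$ and $\overline\sE$ cancel, so that the mapping class group of
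$\Sigma_h$ acts linearly on the object $\HH^{\otimes h}$ of $\sD$. Let
$R_h\subset\HH^{\otimes h}$ be the subobject of invariants, and $p_h$
the orthogonal projection onto it. We use two properties of $p_h$.

a) It factors through $p_n$ applied to any $n$ consecutive factors.

b) The composite of $p_h$ with the insertion of
$\iota_\one:\one\to\HH$ does not depend on the place of insertion.
Indeed, the interchange of two handles acts by the braiding, which is
natural.

By a), the composite in b) is $\epsilon_h\circ p_{h-1}$ for a map
$$\epsilon_h:R_{h-1}\to R_h.$$
The map of the theorem is obtained by applying
$\Hom(B\boxtimes\overline B,\,\cdot\,)$ to the adjoint of
$\epsilon_{g+1}$. Let $n\ge2$ be the integer part of $\Delta^2$. It is
enough to show that $\epsilon_h$ is an isomorphism for $h\ge3n$.

By Lemma \ref{pigeon}, applied to all boundary colours, $\epsilon_n$
is an epimorphism. As $\sD$ is semisimple, there is a morphism
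$s:\HH^{\otimes n}\to\HH^{\otimes(n-1)}$ with
\begin{gather}\label{short}
p_n\circ(s\otimes\iota_\one)=p_n.
\end{gather}
For an interval $I\subset\{1,\dots,h\}$ of length $n$, let
$s_I:\HH^{\otimes h}\to\HH^{\otimes(h-1)}$ apply $s$ to the factors in
$I$, and put $\sigma_I=p_{h-1}\circ s_I$. By a), b) and (\ref{short})
we have $\epsilon_h\sigma_I=p_h$. So $\epsilon_h$ is an epimorphism.

Let $I$, $I'$ be disjoint. By a) and (\ref{short}), $\sigma_I$ is
unchanged if we also apply $s\otimes\iota_\one$ to the factors in
$I'$. The same holds with $I$ and $I'$ exchanged. The two resulting
maps differ only in the place where $\iota_\one$ is inserted, so
$\sigma_I=\sigma_{I'}$ by b). As $h\ge3n$, the first and the last
interval are disjoint, and every interval is disjoint from one of
them. Thus $\sigma=\sigma_I$ does not depend on $I$.

The mapping class group of $\Sigma_h$ is generated by Dehn twists
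$T$, each of which is supported on two adjacent handles (cf.
\cite{FM}, Chapter 4). Choosing $I$ disjoint from these two handles,
we see that $\sigma T=\sigma$. Hence $\sigma=\sigma p_h$. Finally,
taking for $I$ the first interval and using a), b) and (\ref{short})
once more, we get
$$\sigma\epsilon_hp_{h-1}=\sigma\circ(\id\otimes\iota_\one)=p_{h-1}.$$
So $\epsilon_h$ has a left inverse.
\end{proof}

\section{The Algebra of Links}

In this section we prove Theorem \ref{links}. We first cut an
arbitrary ribbon graph into pieces whose size is bounded independently
of $k$ and $g$, and then compare these pieces with classical invariant
theory.

\begin{remark}\label{spec}
We use specialization in the following standard form. Let $v$ be the
root of the quantum parameter over which the ribbon structure is
defined. Fix finitely many tensor products of Weyl modules. Over a
Zariski neighbourhood of $v=1$, the spaces of morphisms between them
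are the fibres of vector bundles, compatibly with composition, tensor
product, the ribbon structure and $\Out$. The fibres at $v=1$ are the
spaces of $\fg$-morphisms. For $k$ large, the value of $v$ at level
$k$ lies in this neighbourhood, and the fibres there are the spaces of
morphisms in $\sC$.
\end{remark}

Fix a finite set $\Omega$ of nonzero weights, stable under duality,
which generates the monoid of dominant weights in $\Lambda$. For a word
$w=(\nu_1,\dots,\nu_s)$ in $\Omega$, put
$$L_w=L_{\nu_1}\otimes\cdots\otimes L_{\nu_s},\qquad|w|=\sum\nu_i.$$
If $L_\eta$ is a summand of $L_w$ in $\sC$, then $\eta\le|w|$ in the
dominance order. If $|w|\in\Pi_k$, then $L_{|w|}$ occurs exactly once,
and we write $p_w:L_w\to L_{|w|}$ for the projection. Given an integer
$b$, let $\sB$ be the class of linear combinations of composites of
braidings, their inverses, and maps $\id\otimes f\otimes\id$, where
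$f:L_u\to L_{u'}$ and $u$, $u'$ have length at most $b$.

\begin{lem}\label{gen}
There is $b$, depending only on $G$, such that for $k$ large, for any
word $w$ and any $\mu\in\Pi_k$, the space $\Hom_\sC(L_w,L_\mu)$ is
spanned by the maps $p_u\circ f$, where $|u|=\mu$ and $f:L_w\to L_u$
is in $\sB$. In particular $\Hom_\sC(L_w,\one)\subset\sB$.
\end{lem}

\begin{proof}
Call a map {\it good} if it lies in this span. We use induction on
$(|w|,\rho)$, the empty word being trivial. Write $w=w'\nu$. A map
$L_w\to L_\mu$ is a sum of terms $\phi\circ(f\otimes\id)$ with
$$f:L_{w'}\to L_\eta,\qquad\phi:L_\eta\otimes L_\nu\to L_\mu.$$
Suppose $\eta<|w'|$. By induction $f$ is good, so that we are reduced
to words $u\nu$ with $|u|=\eta$, to which the induction hypothesis
applies. Thus all such terms are good. It remains to treat
$\eta=|w'|$ and $f=p_{w'}$.

Lift $\phi$ to a map of modules over the quantum group. We may assume
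$\phi\ne0$. Put $\delta=\mu-\eta$, and let $v_\eta$, $v_\mu$ denote
highest weight vectors. The {\it symbol} of $\phi$ is the linear form
$\sigma_\phi$ on the weight space $L_\nu[\delta]$ defined by
$$\phi(v_\eta\otimes x)=\sigma_\phi(x)\,v_\mu.$$
It determines $\phi$, because $L_\mu$ is simple and
$v_\eta\otimes L_\nu$ generates $L_\eta\otimes L_\nu$ under the
divided powers $F_i^{(s)}$. The relations $F_i^{(s)}v_\eta=0$ give
\begin{gather}\label{prv}
\sigma_\phi=0\quad\text{on}\quad L_\nu[\delta]\cap F_i^{(s)}L_\nu
\quad\text{for } s>\langle\eta,\alpha_i^\vee\rangle.
\end{gather}
(In this proof $\alpha_i^\vee$ are the simple coroots.) For
$\fg$-modules, when $\eta$ and $\eta+\delta$ are dominant, every
linear form satisfying (\ref{prv}) is a symbol \cite{PRV}. By Remark
\ref{spec} the same holds in $\sC$ if $\eta$ is bounded and $k$ is
large.

Choose $c_0$ such that $|\langle\delta',\alpha_i^\vee\rangle|\le c_0$
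for all $i$ and all weights $\delta'$ of the modules $L_{\nu'}$,
$\nu'\in\Omega$. Then $F_i^{(s)}$ vanishes on these modules for
$s>c_0$. For each $i$, select $c_0$ letters of $w'$ which pair
positively with $\alpha_i^\vee$, or all of them if there are fewer.
After braiding, we may assume that $w'=u_1u_0$, where $u_0$ consists
of the selected letters. Put $\eta_j=|u_j|$. Then $\eta_1\in\Pi_k$,
the weight $\eta_0$ is bounded, and
$$\min(\langle\eta_0,\alpha_i^\vee\rangle,c_0)
=\min(\langle\eta,\alpha_i^\vee\rangle,c_0)\quad\text{for all }i.$$
It follows that $\mu_0=\eta_0+\delta$ is dominant, and that the
conditions (\ref{prv}) are the same for $\eta_0$ and for $\eta$. So
there is $\phi_0:L_{\eta_0}\otimes L_\nu\to L_{\mu_0}$ with the same
symbol as $\phi$. Let $p:L_{\eta_1}\otimes L_{\mu_0}\to L_\mu$ be the
projection, and put
$$\psi=p\circ\Big(p_{u_1}\otimes\big(\phi_0\circ(p_{u_0}\otimes\id)
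\big)\Big):L_w\to L_\mu.$$
The weight $\mu_0\in\Lambda$ is bounded. Hence
$\phi_0\circ(p_{u_0}\otimes\id)=p_{u'}\circ f'$ for a map
$f':L_{u_0\nu}\to L_{u'}$ between words of bounded length. This fixes
$b$, and shows that $\psi$ is good.

On the other hand, the restriction of $\psi$ to the summand
$L_\eta\otimes L_\nu$ has symbol $\sigma_\phi$, since
$v_\eta=v_{\eta_1}\otimes v_{\eta_0}$. So it is $\phi$. Therefore
$\psi-\phi\circ(p_{w'}\otimes\id)$ is a sum of terms of the kind
already treated, and $\phi\circ(p_{w'}\otimes\id)$ is good.
\end{proof}

The group $\Out$ acts on $U$, fixing a highest weight vector and the
invariant pairing. So it acts on $E_t=\Hom_\sC(\one,U^{\otimes t})$.

\begin{lem}\label{tangle}
Fix an even integer $t$. For all sufficiently large $k$, the space
$E_t^{\Out}$ is spanned by the tangles in a ball coloured by $U$.
\end{lem}

\begin{proof}
Consider first $v=1$. Let $H\subset\GL(U)$ be the group preserving the
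invariant symmetric form and the Casimir tensor in
$\fg\otimes\fg\subset\End(U^{\otimes2})$. An element of $H$ normalizes
$\fg$. By Schur's lemma it therefore lies, up to sign, in the image of
$G\rtimes\Out$. So every element of $E_t^{\Out}$ is $H$-invariant. By
\cite{S}, if a set of tensors on a Hilbert space is closed under
adjoints, then the invariants of its stabilizer are spanned by the
tensors obtained from this set and the identity by tensor products and
contractions. Thus $E_t^{\Out}$ is spanned by diagrams made of
transpositions, caps, cups and Casimir tensors.

Now let $v$ vary, and let $R$ be the braiding of $U\otimes U$. Up to a
nonzero constant, the Casimir tensor is the value at $v=1$ of
$(R^2-1)/(v-1)$. So each of the above diagrams is the value at $v=1$
of a regular section of the bundle $E_t^{\Out}$, which for $v\ne1$ is
a linear combination of tangles. Finitely many such sections span the
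fibre at $v=1$, hence all but finitely many fibres.
\end{proof}

We can now prove Theorem \ref{links}.

\begin{proof}
Put ${\bf V}=\bigoplus_{\mu\in\Pi_k}V_g(L_\mu)$. Ribbon graphs act on
${\bf V}$, preserving each summand. A graph $\ell$ with simple colours
has a class $[\ell]$ in the first homology of $\Sigma_g$ with
coefficients in the character group of $Z_G$. Passing a loop coloured
by $J_z$ through $\ell$, we see that conjugation by $W_{J_z}(\gamma)$
multiplies $W(\ell)$ by the value at $z$ of the intersection number of
$\gamma$ and $[\ell]$. Conjugation by an element of $\Out$ applies
this element to the colours and coupons of $\ell$. In particular links
coloured by $U$ commute with $F$.

Conversely, let $x\in\End_F(V_g)$, and extend it by zero to ${\bf V}$.
We proceed in three steps.

i) The operator $x$ is a linear combination of ribbon graphs. Indeed,
for $y,y'\in V_g(L_\mu)$, the endomorphism $y\circ{y'}^*$ of
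$\HH^{\otimes g}$ is obtained, up to a nonzero scalar, as follows.
Stack the graph along the longitudes which represents ${y'}^*$, the
projectors $D^{-1}\sum_Yd_YW_Y(\alpha_i)$ onto the colour $\one$ of
the meridians, and the graph which represents $y$. Then join the two
free legs coloured by $L_\mu$.

ii) Retracting $\Sigma_g$ onto a bouquet of $2g$ circles, we may
assume that each graph has one coupon and $2g$ edges with simple
colours. These graphs are eigenvectors for conjugation by the
$W_{J_z}(\gamma)$. Since $x$ is invariant, we may discard all those
for which some colour is not in $\Lambda$. Each remaining colour is a
summand of some $L_w$. So we can replace the edges by parallel strands
with colours in $\Omega$, absorbing the projectors into the coupon. We
apply Lemma \ref{gen} to this coupon. Each $L_\nu$, $\nu\in\Omega$, is
a summand of a fixed tensor power of $U$, by Remark \ref{spec} and
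because classically $U$ is a faithful self-dual representation of
$G/Z_G$. Thus $x$ is a linear combination of graphs whose edges are
coloured by $U$ and whose coupons lie in spaces $E_t$ with $t\le t_0$.
Here $t_0$ depends only on $G$.

iii) The restriction to $V_g$ of $\sum_{\tau\in\Out}\tau x\tau^{-1}$
is $|\Out_\lambda|\,x$. So it remains to express by links the
$\Out$-average of one of the graphs found in ii). Its coupons are then
given by an $\Out$-invariant tensor in
$E_{t_1}\otimes\cdots\otimes E_{t_s}$. Let
$\Out'=\Out\times\{\pm1\}$, where $-1$ acts on $E_t$ by $(-1)^t$.
Since $\sum t_i$ is twice the number of edges, the tensor is
$\Out'$-invariant. By Noether's bound, the polynomial invariants of
$\Out'$ in any representation are generated in degrees at most
$|\Out'|\le12$. Taking the multilinear part, we see that our tensor is
a sum of products of $\Out'$-invariant tensors, each involving at most
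$12$ coupons.

For each such product, bring together by an isotopy the coupons which
belong to the same factor. They become a single coupon in
$E_t^{\Out}$, where $t$ is even and $t\le12t_0$. By Lemma \ref{tangle}
this coupon is a linear combination of tangles, once $k$ exceeds a
constant depending only on $G$. Replacing all the coupons in this way,
we obtain a linear combination of links coloured by $U$. Hence
$x\in\sW$.
\end{proof}

\end{document}
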